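\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{{\mathrm i}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ze}{\zeta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
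\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title{On the parametric resurgence of\\ rapidly forced Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for any polynomial Hamiltonian with one degree of freedom and a fast periodic forcing, the formal solution of the Hamilton--Jacobi equation is resurgent in the small parameter. The singularities of its Borel transform lie among the periods of the time form on the energy curve, multiplied by~$\I$. For Poincar\'e's forced pendulum they lie on an explicit lattice, the stable and unstable manifolds are Borel sums, and their splitting is given to every exponential order by a contour integral in the Borel plane. The forcing is not assumed to be small. The proof rests on a uniform estimate for the analytic continuation of weighted convolutions.
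\end{abstract}

\section{Introduction}

The pendulum with Hamiltonian
\begin{equation}\label{eqPoin}
\tfrac12p^2+(\cos q-1)\big(1-\mu\sin(t/\eps)\big)
\end{equation}
is the model, going back to Poincar\'e \cite{Poi}, of the divergence of perturbation theory. Its stable and unstable manifolds have the same expansion in powers of~$\eps$, and their splitting is exponentially small. The leading term of such splittings has been computed in \cite{DS}, \cite{Tre}, \cite{GOS} and many other works. \'Ecalle's theory \cite{Eca81} suggests much more: the common expansion should be resurgent in~$1/\eps$, and its Borel transform should contain all the exponentially small terms. This is called \emph{parametric resurgence}, since the resurgent variable is a parameter of the equation; see \cite{Sau06}.

Sauzin carried out this programme in \cite{Sau95} for the simplified problem in which $\sin(t/\eps)$ is replaced by $\ee^{\I t/\eps}$. All Fourier indices are then positive, and each harmonic of the solution results from finitely many operations. For~\eqref{eqPoin} itself, resurgence was proved in \cite{OSS} for the inner equation, a limit equation from which $\eps$ has disappeared. To our knowledge the resurgence in~$\eps$ has remained open. For the parallel question about the linear Schr\"odinger equation, see \cite{Nik}.

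The stability of resurgent functions under convolution \cite{Sau12} and under nonlinear operations \cite{Sau15}, \cite{KS} does not settle the matter, because the singularities now move with the space variable. One has to handle \'Ecalle's \emph{weighted} convolutions \cite{Eca94}. Sauzin proposed in \cite{Sau15} to control them by deforming their simplex of integration, and the question is raised again in \cite{DO}. For a real forcing the weights have both signs and are unbounded, and infinitely many weighted convolutions contribute to each harmonic. We thus need estimates, on every sheet, which are exponential in the number of factors and independent of the weights.

We obtain such estimates on any compact Riemann surface with a meromorphic differential. They yield parametric resurgence for every rapidly forced polynomial Hamiltonian with one degree of freedom, at every energy. Section~\ref{secformal} describes the equation and Section~\ref{secweighted} expands its solution into weighted convolutions. Section~\ref{secmain} states the main result, Theorem~\ref{thmmain}, and its consequences for the pendulum, Theorem~\ref{thmpend}. The remaining sections contain the proofs.

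Deforming the domain of integration by the flow of a non-autonomous vector field is the method of \cite{Sau12}, \cite{Sau15}, \cite{KS}, and it was combined with tree expansions in \cite{Kam}. What is new here is the vector field. It is the field of least norm for a logarithmic metric on a configuration space, and its speed is bounded by a duality argument from optimal transport.

\section{The formal solution of the Hamilton--Jacobi equation}\label{secformal}

Paths are piecewise~$C^1$. We write $\D_\rho=\{|\ze|<\rho\}$ and $z=1/\eps$. The Borel transform of $\ph=\sum_{n\ge1}c_n\eps^n$ is $\hat\ph=\sum c_n\ze^{n-1}/(n-1)!$.

\begin{Def}\label{defres}
Let $\Om\subset\C$. We say that $\ph$ is resurgent with singularities in~$\Om$ if there are $\rho>0$ and finite sets $\Om_L\subset\Om$, $L>0$, such that $\hat\ph$ converges in~$\D_\rho$ and continues analytically along every path of length $\le L$ which starts in~$\D_\rho$ and avoids~$\Om_L$.
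\end{Def}

The germ $\hat\ph$ is then endlessly continuable in the sense of \cite{KS}. If $\Om$ is closed and discrete, it is $\Om$-continuable in the sense of \cite{Sau12}.

Let $X$ be a compact connected Riemann surface and $\varpi\neq0$ a meromorphic $1$-form on~$X$. Let $X^\circ$ be the complement of its poles, $\Sigma\subset X^\circ$ a non-empty finite set containing its zeros, and $X^*=X^\circ\setminus\Sigma$. The local primitives~$u$ of~$\varpi$ are coordinates on~$X^*$, unique up to translation. Thus $\pa_u$ is globally defined, and tangent vectors are complex numbers. The flat metric $|\varpi|$ is complete on~$X^\circ$.

Fix $r_0\in(0,1]$ so small that the flat disc of centre~$y$ and radius $\min\{r_0,\dist(y,\Sigma)\}$ is embedded for every $y\in X^*$; its points are written $y+w$. Fix a smooth $1$-Lipschitz function $r$ on~$X^*$ which lies between this radius and its half, and put
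\[
h(y)=\ee^{\dist(y,\Sigma)}/r(y)\ge1,\qquad\text{so that}\quad|\dd\log h|\le2|\varpi|/r.
\]
A meromorphic function on~$X$ without poles in~$X^*$ is bounded by a constant times a power of~$h$. For a finite set $Z$ with $\Sigma\subset Z\subset X^\circ$, we define the group of periods
\[
\Om(Z)=\{\,\omega_\Gamma\mid\Gamma\in H_1(X^\circ,Z;\Z)\,\},\qquad\omega_\Gamma=-\I\int_\Gamma\varpi.
\]

\begin{Def}
A function $R(y,\tau,Y,\eps)$, $2\pi$-periodic in~$\tau$, is tame if there are $C,a,\sigma>0$ such that it is holomorphic and bounded by $Ch(y)^a$ for $y\in X^*$, $|\IM\tau|<\sigma$ and $|Y|,|\eps|<1/(Ch(y)^a)$.
\end{Def}

We study the equation
\begin{equation}\label{eqHJ}
z\,\pa_\tau T+\pa_uT+R(y,\tau,\pa_uT,\eps)=0,
\end{equation}
where $R$ is tame and \emph{both $R$ and $\pa_YR$ have zero mean in~$\tau$ at $Y=\eps=0$}. Substitute $T=\sum_{n\ge1}T_n\eps^n$, with $T_n$ periodic in~$\tau$. Order~$0$ gives the oscillating part of~$T_1$. At order $n\ge1$, the mean of the equation gives the mean of $\pa_uT_n$, and the remainder gives the oscillating part of~$T_{n+1}$. So $T$ exists locally and is unique up to a constant series, and
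\[
Y=\pa_uT
\]
is a uniquely determined series with coefficients holomorphic on $X^*\times\{|\IM\tau|<\sigma\}$. We call $Y$ the formal solution.

\begin{exa}\label{exaH}
Let $H(q,p,\tau,\eps)$ be a polynomial in $q,p$, or in $\ee^{\pm\I q},p$, whose coefficients are $2\pi$-periodic in~$\tau$ and holomorphic near $\R\times\{0\}$. Let $H_0(q,p)$ be its mean at $\eps=0$, and let $E\in\C$. With $\tau=t/\eps$, the Hamilton--Jacobi equation is
\[
z\,\pa_\tau S+H(q,\pa_qS,\tau,\eps)=E.
\]
Let $X$ be the smooth compact model of a component of $\{H_0=E\}$ on which $v=\pa_pH_0$ is not identically zero, and let $\varpi=\dd q/v$ be the time form. Then $S=\int p\,\dd q+T$ leads to~\eqref{eqHJ}, with
\[
R=H(q,p+Y/v,\tau,\eps)-E-Y.
\]
Our hypotheses hold once $\Sigma$ contains the points of~$X^\circ$ which lie at infinity or where $v=0$. The formal invariant curve is $\pa_qS=p+Y/v$. Its action along a loop~$\alpha$ is $\oint_\alpha p\,\dd q+\oint_\alpha Y\varpi$.
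\end{exa}

\begin{exa}\label{exapend}
Let $H=\frac12p^2+(\cos q-1)(1-f(\tau))$, where $f$ is real-analytic and $2\pi$-periodic with zero mean, and let $E=0$. The separatrix is $q=4\arctan\ee^u$, $p=2/\cosh u$. Here $X$ is the sphere with coordinate~$\ee^u$, $X^\circ=\C^*$, $\Sigma=\{\pm\I\}$ and
\begin{equation}\label{eqRpend}
R=c(u)Y^2+g(u)f(\tau),\qquad c=\tfrac18\cosh^2u,\quad g=2/\cosh^2u.
\end{equation}
The group $\Om(\Sigma\cup\{\ee^u\})$ is
\[
\Om^u=\Z\big(\tfrac\pi2+\I u\big)+\Z\big(\tfrac\pi2-\I u\big),
\]
which is a lattice when $\RE u\ne0$.
\end{exa}

\section{The expansion into weighted convolutions}\label{secweighted}

We say that $R$ is \emph{prepared} if $R(y,\tau,Y,0)=O(Y^2)$. One step of averaging brings us to this case.

\begin{lemma}\label{lemprep}
Let $A_0$ and $A_1$ be the primitives in~$\tau$, with zero mean, of $R$ and $\pa_YR$ at $Y=\eps=0$. The substitution
\begin{equation}\label{eqprep}
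T(u,\tau)=-\eps A_0(u,\tau)+T'\big(u-\eps A_1(u,\tau),\tau\big)
\end{equation}
turns~\eqref{eqHJ} into an equation of the same form for~$T'$, with a tame and prepared~$R'$.
\end{lemma}

\begin{proof}
Put $u'=u-\eps A_1$ and $Y'=\pa_{u'}T'$. Then $Y=-\eps\pa_uA_0+(1-\eps\pa_uA_1)Y'$ and
\[
R'=R(u,\tau,Y,\eps)-\pa_\tau A_0-Y'\pa_\tau A_1+Y-Y',
\]
which is $O(Y'^2)$ at $\eps=0$. On a flat disc of centre $y$ and radius $r(y)/2$, the function $h$ varies by a bounded factor, and $1/r\le h$. By the Cauchy inequalities, $A_0$, $A_1$ and their $u$-derivatives are thus bounded by powers of~$h$. Hence, for $|\eps|<1/(C'h^{a'})$ with $C',a'$ large, the contraction principle gives $u$ as a holomorphic function of $(u',\tau,\eps)$ with $|u-u'|<r/4$. It follows that $R'$ is tame.
\end{proof}

For $k\in\Z\setminus\{0\}$, let
\[
I_k=(z-\I\pa_u/k)^{-1}=\sum_{j\ge0}\eps^{j+1}(\I\pa_u/k)^j.
\]
If $F$ does not depend on~$\eps$, the Borel transform of $I_kF$ is $F(y+\I\ze/k)$. If $F$ is a series without constant term, it is $\int_0^\ze\hat F(y+\I\xi/k,\ze-\xi)\,\dd\xi$.

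\begin{Def}
A weighted tree is a finite tree with a root~$o$, a non-zero integer $k_v$ for each vertex $v\ne o$, and an integer $m_v\ge\deg(v)+2$ for each vertex~$v$. We denote by $v^-$ the parent of~$v$, by $n$ the number of edges, and we set $M=\sum m_v$.
\end{Def}

Given holomorphic functions $F_v$ on~$X^*$, define $J_v=F_v\prod_{w^-=v}I_{k_w}J_w$, starting from the leaves, and put $J=J_o$. If $n\ge1$ and $|\ze|<r(x)$, then
\begin{equation}\label{eqJ}
\hat J(x,\ze)=\ze^{n-1}\int_\Delta\prod_vF_v(y_v)\,\dd s,\qquad y_o=x,\quad y_v=y_{v^-}+\I s_v\ze/k_v,
\end{equation}
where $\Delta=\{(s_v)_{v\ne o}\mid s_v\ge0,\ \sum s_v=1\}$ has mass $1/(n-1)!$. For a tree without branching this is, up to normalisation, a weighted convolution of \cite{Eca94}. The integers $m_v$ will only serve to record the growth of the~$F_v$.

\begin{lemma}\label{lemtree}
If $R$ is prepared, then $Y$ is the sum of a family of terms
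\[
A\,\ee^{\I k\tau}\eps^{l-n}J,\qquad A\in\C,\quad k\in\Z,\quad l\ge1,
\]
where $J$ is attached to a weighted tree with $n\le2l$ and $M\le11l$, and to functions with $|F_v|\le h^{am_v}$. The sum of $|A|$ over the terms with a given~$l$ is at most~$C^l$.
\end{lemma}

\begin{proof}
Write $R=\sum R_{b,l,j}(y)Y^b\eps^l\ee^{\I j\tau}$. Then $|R_{b,l,j}|\le(Ch^a)^{b+l+1}\ee^{-\sigma|j|}$, and $l\ge1$ whenever $b\le1$. In Fourier components, \eqref{eqHJ} gives
\begin{equation}\label{eqmodes}
Y_0=-R(Y)_0,\qquad Y_k=-(1-zI_k)R(Y)_k\quad(k\ne0).
\end{equation}
This is a contraction for the $\eps$-adic topology. Iterating it, we get a sum over planar rooted trees whose nodes carry labels $(b,l,j)$, where $b$ is the number of children. Each node has an outgoing line, and we put a vertex~$o$ at the free end of the last one. A line carries the sum~$k$ of the indices~$j$ of the subtree from which it issues. It also carries the operator~$1$ or, if $k\ne0$, either of the operators $1$ and $-zI_k$.

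Contract the lines which carry the operator~$1$. For a vertex~$v$ of the resulting tree, let $m_v=3+\sum(b+l+1)$, the sum being over the nodes merged into~$v$. Let $F_v$ be the product of their coefficients $R_{b,l,j}$, each divided by $C^{b+l+1}\ee^{-\sigma|j|}$. These constants and the sign go into~$A$.

Now let $l$ denote the total of the labels~$l$. There are at most $l$ nodes with $b\le1$, and fewer nodes with $b\ge2$ than leaves. So there are at most $2l$ nodes, whence $n\le2l$ and $M\le11l$. Apart from the indices~$j$, the number of choices is exponential in~$l$, and each index~$j$ contributes a factor $\sum_j\ee^{-\sigma|j|}$. Since $J=O(\eps^n)$, each term is $O(\eps^l)$, and the sum converges absolutely at each order in~$\eps$.
\end{proof}

\section{Main result}\label{secmain}

Let $U\subset X^*$ be a closed flat disc. The groups $H_1(X^\circ,\Sigma\cup\{x\};\Z)$, $x\in U$, are all identified with $H_1(X^\circ,\Sigma\cup U;\Z)$. The period $\omega_\Gamma(x)$ of a class~$\Gamma$ is a constant plus an integer multiple of $\I u(x)$.

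\begin{thm}\label{thmmain}
Let $Y$ be the formal solution of~\eqref{eqHJ}, and let $\tau\in\R$.
\begin{enumerate}[(i)]
\item For every $x\in X^*$, the series $Y(x,\tau)$ is resurgent with singularities in $\Om(\Sigma\cup\{x\})$.

More precisely, for $x$ in the interior of~$U$, one can take $\rho$ independent of~$x$ and $\Om_L(x)=\{\omega_\Gamma(x)\mid\Gamma\in\Lambda_L\}$, where the finite set $\Lambda_L$ does not depend on $x$, $\tau$ or~$R$. The continuation along a given path is jointly holomorphic in $(x,\ze)$, and locally bounded uniformly in~$\tau$.
\item For every path $\alpha$ of~$X^*$ from $x_0$ to~$x_1$, the series $\int_\alpha Y\varpi$ is resurgent with singularities in $\Om(\Sigma\cup\{x_0,x_1\})$. If $\alpha$ is a loop, it is resurgent with singularities in~$\Om(\Sigma)$.
\end{enumerate}
\end{thm}

In particular, the formal invariant curves of Example~\ref{exaH}, their generating functions and their actions are all resurgent.

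To state the result on the pendulum, let $K_N=(2N+1)\pi/4$. For small $u>0$, let $\ga_N$ be the path obtained from $[0,K_N]$ as follows. For $m=1,\dots,N$, replace the real diameter of the circle $|\ze-m\pi/2|=1/2$ by three arcs: the upper half-circle, the diameter run backwards, and the lower half-circle. The backward diameter avoids the centre, on either side, by a half-circle of radius~$u/2$.

\begin{thm}\label{thmpend}
Consider the pendulum of Example~\ref{exapend}, with $T$ normalised to vanish at $u=-\infty$, and let $\tau\in\R$.
\begin{enumerate}[(i)]
\item If $\RE u\ne0$, the germs $\hat Y(u,\tau,\cdot)$ and $\hat T(u,\tau,\cdot)$ are $\Om^u$-continuable.
\item If $\pm\RE u>0$, then $\hat Y$ is holomorphic for $|\IM\ze|<|\RE u|$, and $Y^\pm=\int_0^\infty\ee^{-\ze/\eps}\hat Y\,\dd\ze$ converges for small $\eps>0$. These functions extend analytically to a neighbourhood of $u=0$. For real~$u$, the graphs
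\[
p^\pm=\frac2{\cosh u}+\frac{\cosh u}2\,Y^\pm,\qquad q=4\arctan\ee^u,
\]
are the unstable manifold of $(0,0)$ (sign~$-$) and the stable manifold of $(2\pi,0)$ (sign~$+$).
\item For every $N\ge1$ there is $u_N>0$ such that, for $0<u<u_N$, the germ $\hat Y$ continues along~$\ga_N$ and
\[
p^--p^+=\frac{\cosh u}2\Big(\int_{\ga_N}-\int_0^{K_N}\Big)\ee^{-\ze/\eps}\,\hat Y(u,\tau,\ze)\,\dd\ze+O(\ee^{-K_N/\eps})
\]
as $\eps\to0^+$, uniformly in~$\tau$.
\end{enumerate}
\end{thm}

\begin{rem}
The part of $\hat Y$ which is linear in~$f$ is $-\sum_k\frac{f_k}{\I k}\,g'(u+\I\ze/k)\,\ee^{\I k\tau}$, and its residues in~(iii) give Melnikov's approximation. For $f=\mu\sin\tau$ and $\RE u\ne0$, it has triple poles at $\omega=\frac\pi2\pm\I u$. Our estimates are locally uniform in $\mu\in\C$, so the integral of $(\ze-\omega)^2\hat Y$ along a small circle around~$\omega$ is a non-zero entire function of~$\mu$. Both generators of~$\Om^u$ are therefore true singularities, for all $\mu$ outside a discrete set. We do not claim that every period is singular, and we do not describe the nature of the singularities.
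\end{rem}

\section{Proof of the main result: Analytic part}\label{secan}

We treat three cases together:
\begin{enumerate}[(a)]
\item $\alpha$ is a point $x\in U$, and $Z=\Sigma\cup\{x\}$;
\item $\alpha$ is a path with endpoints $x_0\ne x_1$, and $Z=\Sigma\cup\{x_0,x_1\}$;
\item $\alpha$ is a loop, and $Z=\Sigma$.
\end{enumerate}
In (b) and (c) we may assume that $\alpha$ is a smooth immersion. Let $\rho$ be half the minimum of~$r$ on~$U$ in case~(a), and on~$\alpha$ otherwise. \emph{Constants denoted by~$C$ never depend on the weighted tree, on $x\in U$ or on~$\tau$.}

Fix a weighted tree with $n\ge1$. In case~(a) its root is \emph{fixed} at~$x$. In case~(b) we add two fixed vertices, located at $x_0$ and~$x_1$, and join each of them to the root by an edge. All other vertices are \emph{moving}, and their number~$d$ is $n$ or $n+1$. Their positions form a point $y=(y_v)$ of $\cC=(X^*)^d$. Tangent vectors are written $w=(w_v)\in\C^d$, with the convention $w_v=0$ for a fixed vertex. An edge $vv'$ is \emph{collapsed} at~$y$ if $y_v=y_{v'}$.

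For the vertices $v\ne o$ of the tree, put $\vartheta_v=-\I k_v(\dd u_v-\dd u_{v^-})$. Their sum is the closed form
\[
\vartheta=-\I\sum_v\nu_v\,\dd u_v,\qquad\nu_v=k_v-\sum_{w^-=v}k_w\in\Z\quad(k_o=0).
\]
Let $\cS$ be $\Delta$, $[0,1]\times\Delta$ or $(\R/\Z)\times\Delta$ in the three cases respectively. Formula~\eqref{eqJ}, with the root running along~$\alpha$, defines a configuration $\iota(\ze,s)$ for $s\in\cS$ and $|\ze|<2\rho$. We have $\iota^*\vartheta=\dd\ze$, and on each face of~$\cS$ a corresponding edge is collapsed. The germ to be continued is
\[
\hat J_\alpha(\ze)=\ze^{n-1}\int_\cS F\big(\iota(\ze,s)\big)\,\dd\mathfrak s,\qquad F(y)=\prod_vF_v(y_v),
\]
where $\dd\mathfrak s=\dd s$ in case~(a) and $\dd\mathfrak s=\alpha^*\varpi\wedge\dd s$ otherwise.

\begin{Def}
An adapted vector field is a smooth map $V\colon\cU\to\C^d$, defined on an open set $\cU\subset\cC$, such that $\vartheta(V)=1$, and $V_v=V_{v'}$ wherever an edge $vv'$ is collapsed.
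\end{Def}

Let $\ga\colon[0,1]\to\C$ be a polygonal path with $\ze_0=\ga(0)\in\D_\rho\setminus\{0\}$. Let $\Phi_t$ be the flow of
\begin{equation}\label{eqflow}
\dot y=\ga'(t)\,V(y),
\end{equation}
and put $y(t,s)=\Phi_t(\iota(\ze_0,s))$. The map $(\varrho,s)\mapsto\Phi_t(\iota(\varrho\ze_0,s))$ depends on $d$ real variables. We denote by $\cJ(t,s)$ the complex determinant of its $d$ partial derivatives at $\varrho=1$. Note that $\cJ(0,s)\ne0$.

\begin{lemma}\label{lemcont}
Suppose that $V$ is adapted and that $y(t,s)$ exists in~$\cU$ for all $(t,s)\in[0,1]\times\cS$. Then $\hat J_\alpha$ continues analytically along~$\ga$, and its value at~$\ga(t)$ is
\begin{equation}\label{eqvalue}
\ze_0^{n-1}\int_\cS F\big(y(t,s)\big)\,\frac{\cJ(t,s)}{\cJ(0,s)}\,\dd\mathfrak s.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta$ be the product of $F$, of all the~$\vartheta_v$ and, in cases (b) and~(c), of~$\dd u_o$. It is a holomorphic form of top degree, hence closed, and we can write $\Theta=\vartheta\wedge\Theta'$. We choose its sign so that $\iota^*\Theta=F\ze^{n-1}\dd\ze\wedge\dd\mathfrak s$.

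Consider a smooth map $\Psi(t,\ze,s)\in\cC$ such that $\Psi^*\vartheta=\dd\ze$, and such that on each face of~$\cS$ the corresponding edge is collapsed. Then $\Psi^*\Theta$ vanishes on the faces. By Stokes' theorem, its integral over~$\cS$ is a closed $1$-form in $(t,\ze)$. This form is $K\,\dd\ze$, with $K(t,\ze)=\int_\cS\Psi(t,\ze,\cdot)^*\Theta'$. Therefore $K$ is holomorphic in~$\ze$ and locally independent of~$t$.

First let $\Psi(t,\ze,s)$ be obtained from $y(t,s)$ by following the field $(\ze-\ga(t))V$ for unit time. By compactness this is defined when $|\ze-\ga(t)|$ is small, and both requirements hold because $V$ is adapted. The germs $K(t,\cdot)$ thus form an analytic continuation along~$\ga$. Next let $\Psi(t,\ze,s)$ be obtained from $\iota(\ze_0+t(\ze-\ze_0),s)$ by following $(1-t)(\ze-\ze_0)V$ for unit time. This shows that the first of these germs is~$\hat J_\alpha$.

Finally $\Phi_t^*\vartheta=\vartheta$, since $\vartheta$ is closed and $\vartheta(V)$ is constant. As $\Theta/F$ has constant coefficients, the pull-back of $\Theta'$ by $s\mapsto y(t,s)$ is $\ze_0^{n-1}$ times the integrand of~\eqref{eqvalue}.
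\end{proof}

Suppose that finite sets $\Lambda_L\subset H_1(X^\circ,Z;\Z)$ containing~$0$ are given, and let $\Om_L$ be the set of periods of~$\Lambda_L$. An \emph{$(L,\de)$-path} is a polygonal path of length $\le L$ which starts in~$\D_\rho$ and stays at distance $\ge\de$ from~$\Om_L$. Its existence forces $\de<\rho<r_0$.

\begin{lemma}\label{lemsum}
Assume that the sets $\Lambda_L$ can be chosen, independently of $x\in U$, with the following property. For all $L,\de,a>0$ there is $C$ such that, whenever $|F_v|\le h^{am_v}$, the germ $\hat J_\alpha$ continues along every $(L,\de)$-path and satisfies there
\begin{equation}\label{eqbound}
|\hat J_\alpha|\le C^M/(n-1)!.
\end{equation}
Then Theorem~\ref{thmmain} holds, with $\Lambda_{L+1}$ in place of~$\Lambda_L$.
\end{lemma}

\begin{proof}
Let $\ga$ have length $\le L$, start in~$\D_\rho$ and avoid~$\Om_{L+1}$. Replacing it by an inscribed polygon, we may assume that it is polygonal and at distance $\ge2\de$ from~$\Om_{L+1}$. Appending segments, we see that \eqref{eqbound} holds on the discs of radius~$\de$ centred on~$\ga$. By~\eqref{eqJ} it also holds on $\D_{3\rho/2}$.

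Suppose first that $R$ is prepared, and consider a term of Lemma~\ref{lemtree}. If $1\le n\le l$, the Borel transform of $\eps^{l-n}J_\alpha$ is the $(l-n)$-fold primitive of~$\hat J_\alpha$. If $n>l$, it is the derivative of order $n-l$. On~$\D_\rho$ and on the discs of radius~$\de/2$, it is bounded respectively by
\[
\frac{C^M(L+2)^{l-n}}{(n-1)!\,(l-n)!}\qquad\text{and}\qquad\frac{C^M(2/\de)^{n-l}(n-l)!}{(n-1)!}.
\]
Since $n\le2l$ and $M\le11l$, both are at most $C^l/(l-1)!$ with a larger~$C$. The same bound is obvious when $n=0$. So the Borel transform of the expansion converges normally on these discs, which gives the continuation.

In case~(a), the discs and the bounds can be kept for all $x'$ near~$x$. The germ at the origin is holomorphic in $(x',\ze)$, and re-expanding its Taylor series from one disc to the next propagates this property along~$\ga$.

In general, the above applies to the solution $Y'$ of the prepared equation of Lemma~\ref{lemprep}. By~\eqref{eqprep},
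\begin{gather*}
Y=-\eps\pa_uA_0+(1-\eps\pa_uA_1)\sum_{j\ge0}\frac{(-\eps A_1)^j}{j!}\,\pa_u^jY',\\
\int_\alpha Y\varpi=\int_\alpha Y'\varpi+\Big[-\eps A_0+\sum_{j\ge1}\frac{(-\eps A_1)^j}{j!}\,\pa_u^{j-1}Y'\Big]_{x_0}^{x_1}.
\end{gather*}
The Cauchy inequalities in~$x$ give $|\pa_u^j\hat Y'|\le C^{j+1}j!$ along~$\ga$. Multiplication by~$\eps^j$ is a $j$-fold integration, which contributes $(L+2)^j/j!$. Both series thus converge normally in the Borel plane. In case~(b) we enlarge $\Om_L$ by the finite sets attached to $x_0$ and~$x_1$; in case~(c) the bracket vanishes.
\end{proof}

\section{Proof of the main result: Geometric part}\label{secgeo}

\subsection{The key lemma}

By~\eqref{eqvalue}, the hypothesis of Lemma~\ref{lemsum} is a consequence of the next statement, in which the functions~$F_v$ no longer appear.

\begin{lemma}\label{lemkey}
There are finite sets~$\Lambda_L$, independent of $x\in U$, and an adapted vector field for each weighted tree, with the following property. For all $L,\de>0$ there is $C$ such that, along any $(L,\de)$-path, $y(t,s)$ exists on $[0,1]\times\cS$ and
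\[
\prod_vh\big(y_v(t,s)\big)^{m_v}\le C^M,\qquad|\cJ(t,s)|\le C^M|\cJ(0,s)|.
\]
\end{lemma}

In the rest of this section, the constants $C$ are also independent of $L$ and~$\de$.

\subsection{The vector field}

We need a smooth measure of the length of an edge. Take a smooth function $\chi_0\colon\R\to[0,1]$ equal to~$1$ on $(-\infty,1/16]$ and to~$0$ on $[1/4,\infty)$. For $y,y'\in X^*$, put $\chi=\chi_0(|\xi|^2/r(y)^2)$ if $y'=y+\xi$ with $|\xi|<r(y)$, and $\chi=0$ otherwise. Define $\lambda(y,y')\ge0$ by
\[
\lambda^2=\chi|\xi|^2+(1-\chi)\big(r(y)^2+r(y')^2\big).
\]
The function $\lambda^2$ is smooth and vanishes exactly on the diagonal. Moreover
\begin{gather}
\min\{\dist(y,y'),\,r(y)+r(y')\}\le C\lambda,\label{eqlam1}\\
|\dd\log\lambda\,(w,w')|\le C\Big(\frac{|w-w'|}\lambda+\frac{|w|}{r(y)}+\frac{|w'|}{r(y')}\Big).\label{eqlam2}
\end{gather}
Both are clear where $\chi$ is locally equal to $0$ or~$1$. Elsewhere they hold because $\lambda$, $|\xi|$, $r(y)$ and $r(y')$ are comparable.

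For $y\in\cC$ and $w\in\C^d$, set
\begin{equation}\label{eqnorm}
\|w\|^2=\sum_{v\text{ moving}}m_v\frac{|w_v|^2}{r(y_v)^2}+\sum_{\text{edges }vv'}\frac{|w_v-w_{v'}|^2}{\lambda(y_v,y_{v'})^2},
\end{equation}
where each edge is written with a moving vertex~$v$ first. A collapsed edge contributes $0$ if $w_v=w_{v'}$, and $+\infty$ otherwise. At most $m_v$ edges meet at~$v$. Define
\[
Q(y)=\max\{\,(\nu\cdot w)^2\mid w\in\R^d,\ \|w\|\le1\,\},\qquad\cU=\{Q>0\}.
\]
For $y\in\cU$, let $\ph(y)\in\R^d$ be the vector of least norm such that $\nu\cdot\ph=1$. Then $\|\ph\|=Q^{-1/2}$. Our vector field is
\[
V=\I\ph.
\]
It satisfies $\vartheta(V)=1$, and $V_v=V_{v'}$ on collapsed edges. To see that it is adapted, it remains to check that $Q$ and $\ph$ are smooth.

If no edge is collapsed, \eqref{eqnorm} is given by a real positive definite matrix~$G$, and
\begin{equation}\label{eqphi}
Q=\nu\cdot G^{-1}\nu,\qquad\ph=G^{-1}\nu/Q.
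\end{equation}
Suppose that some edges are collapsed at~$y_*$. Their forms $w_v-w_{v'}$ are linearly independent; take them as the first coordinates on~$\R^d$, and let $\Pi$ be the projection onto these coordinates. Near~$y_*$, the matrix $G$ is the sum of a smooth positive definite matrix~$G_1$ and of the diagonal entries $\lambda^{-2}$ of these edges. Let $D$ be the diagonal matrix with entries $\lambda^2$ in these places and $1$ in the others. Then
\[
G^{-1}=(\Pi+DG_1)^{-1}D,
\]
and $\Pi+DG_1$ is block triangular and invertible at~$y_*$. So $G^{-1}$ extends smoothly. Where edges are collapsed, the extension is the inverse of the form~\eqref{eqnorm} on the subspace where that form is finite. Hence \eqref{eqphi} remains valid, and $V$ is smooth.

\subsection{The speed of the flow}

Choose closed real $1$-forms $\beta_1,\dots,\beta_N$ on~$X^\circ$ which represent a basis of $H^1(X^\circ,Z;\R)$. We take them to vanish near~$Z$, and on~$U$ in case~(a). Near each pole of~$\varpi$ we take them to be constant multiples of $\dd\arg t$, for a local coordinate~$t$. Each of them can be written $\RE(B\varpi)$, with a function $B$ which is bounded and Lipschitz for the flat metric. Indeed, both $B_0=\dd t/(t\varpi)$ and $\dd B_0/\varpi$ are holomorphic at the pole.

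Consider a trajectory $y(t)=y(t,s)$ of~\eqref{eqflow}. We attach to it an integer $1$-chain $\mathsf c(t)$ of~$X^*$. The chain $\mathsf c(0)$ is the sum of the segments from $y_{v^-}$ to~$y_v$ in~\eqref{eqJ}, with multiplicities~$k_v$; its total length, counted with multiplicity, is $|\ze_0|\le1$. The chain $\mathsf c(t)$ is obtained by adding the trajectories $y_v([0,t])$ with multiplicities~$\nu_v$. Thus
\begin{equation}\label{eqchain}
\pa\mathsf c(t)=\sum_v\nu_v\,[y_v(t)],\qquad-\I\int_{\mathsf c(t)}\varpi=\ga(t).
\end{equation}
This chain may become very long, but its periods grow slowly.

\begin{lemma}\label{lemspeed}
As long as the trajectory exists, $\big|\frac{\dd}{\dd t}\int_{\mathsf c(t)}\beta_j\big|\le C|\ga'(t)|$.
\end{lemma}

\begin{proof}
Write $\beta_j=\RE(B\varpi)$ and $w_v=B(y_v)\ph_v$. The derivative is $\RE(\I\ga'\,\nu\cdot w)$, and $|\nu\cdot w|\le Q^{1/2}\|w\|$. It is therefore enough to show that $\|w\|\le C\|\ph\|$. For an edge~$vv'$,
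\[
w_v-w_{v'}=B(y_{v'})(\ph_v-\ph_{v'})+\big(B(y_v)-B(y_{v'})\big)\ph_v.
\]
By~\eqref{eqlam1} and $r\le1$, we have
\[
|B(y_v)-B(y_{v'})|\le C\min\{\dist(y_v,y_{v'}),1\}\le C\lambda(y_v,y_{v'})/r(y_v).
\]
So this edge contributes to~$\|w\|^2$ at most $C$ times its contribution to~$\|\ph\|^2$, plus $C|\ph_v|^2/r(y_v)^2$. We conclude by summing, since at most $m_v$ edges meet at~$v$.
\end{proof}

We can now define, with a sufficiently large constant~$C_0$,
\[
\Lambda_L=\Big\{\,\Gamma\in H_1(X^\circ,Z;\Z)\;\Big|\;\Big|\int_\Gamma\beta_j\Big|\le C_0(L+1)\ \text{ for all } j\,\Big\}.
\]
This is a bounded subset of a lattice, hence a finite set.

\begin{lemma}\label{lemQ}
Along an $(L,\de)$-path, $Q(y(t))\ge\de^2/(CM)$ at $t=0$ and as long as the trajectory exists.
\end{lemma}

\begin{proof}
On the finite set formed by~$Z$ and the points~$y_v(t)$, consider the pseudo-distance
\[
\mathsf d(y,y')=\min\{\dist(y,y'),\ \dist(y,Z)+\dist(y',Z),\ r_0\}.
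\]
The $\nu_v$ are integers with sum zero, so $\pa\mathsf c(t)=\sum_i([a_i]-[a_i'])$ for some points $a_i,a_i'$ of this set. Kantorovich--Rubinstein duality, together with Birkhoff's theorem on bistochastic matrices (see \cite{Vil}), states that
\[
\min_\pi\sum_i\mathsf d(a_i,a'_{\pi(i)})=\max_\psi\sum_i\big(\psi(a_i)-\psi(a_i')\big),
\]
where $\pi$ runs over the permutations and $\psi$ over the real functions which are $1$-Lipschitz for~$\mathsf d$.

Suppose that this number is less than~$\de$. Since $\de<r_0$, each matched pair is joined by a path, or by two paths ending in~$Z$, and the total length is less than~$\de$. These paths form an integer chain~$\mathsf c'$ such that $\mathsf c(t)-\mathsf c'$ is a cycle relative to~$Z$. By Lemma~\ref{lemspeed} its class~$\Gamma$ belongs to~$\Lambda_L$; this is the condition which fixes~$C_0$. But \eqref{eqchain} gives $|\ga(t)-\omega_\Gamma|<\de$, a contradiction.

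Hence there is a $1$-Lipschitz~$\psi$ with $\sum\nu_v\psi(y_v)\ge\de$. It is constant on~$Z$, and we may assume that it vanishes there. Then $w_v=\psi(y_v)$ vanishes at the fixed vertices, and $|w_v|\le2r(y_v)$. By~\eqref{eqlam1}, $|w_v-w_{v'}|\le C\lambda(y_v,y_{v'})$. Thus $\|w\|^2\le CM$ and $\nu\cdot w\ge\de$.
\end{proof}

We have obtained
\begin{equation}\label{eqphibound}
\|\ph\|\le C\sqrt M/\de.
\end{equation}
In particular $|\dot y_v|\le C\sqrt M\,r(y_v)|\ga'|/\de$. The trajectory therefore stays in a compact subset of~$\cU$, and it exists up to $t=1$. Moreover, by the Cauchy--Schwarz inequality,
\[
\Big|\frac{\dd}{\dd t}\sum_vm_v\log h(y_v)\Big|\le2|\ga'|\sum_vm_v\frac{|\ph_v|}{r(y_v)}\le2|\ga'|\sqrt M\,\|\ph\|\le CM|\ga'|/\de.
\]
Since $h(y_v)\le C$ at $t=0$, this proves the first inequality of Lemma~\ref{lemkey}.

\subsection{The Jacobian}

By continuity we may assume that no edge is collapsed at $t=0$. This remains true for all~$t$, since the flow is tangent to the locus where a given edge is collapsed.

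Index the terms of~\eqref{eqnorm} by a single letter~$e$, so that $\|w\|^2=\sum_em_e|\theta_e(w)|^2$. Here $\theta_e$ is a constant real linear form divided by a function~$r_e$, equal to $r$ or to~$\lambda$, and $m_e=1$ for an edge. We have $\sum m_e\le2M$. Let $\kappa_e=\dd\log r_e$. For a vertex, $|\kappa_e|\le|\theta_e|$. For an edge, \eqref{eqlam2} bounds $\kappa_e$ by the forms~$\theta$ of this edge and of its endpoints. Hence
\begin{equation}\label{eqkappa}
|\kappa_e(w)|\le C\|w\|,\qquad\sum_e|\kappa_e(w)|\le C\sum_em_e|\theta_e(w)|\le C\sqrt M\,\|w\|.
\end{equation}
Let $\mathsf n_e\in\R^d$ be the vector which represents $\sqrt{m_e}\,\theta_e$ for the scalar product~$G$; then $\|\mathsf n_e\|\le1$. The derivative of~$G$ in the direction~$w$ is given by
\begin{equation}\label{eqdG}
G^{-1}\,\dd G(w)=-2\sum_e\kappa_e(w)\sqrt{m_e}\;\mathsf n_e\otimes\theta_e.
\end{equation}
Let $\mathsf P\colon w\mapsto w-(\nu\cdot w)\ph$ be the orthogonal projection onto $\ker\nu$. Differentiating~\eqref{eqphi}, we find
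\begin{equation}\label{eqdphi}
\dd\ph(w)=-\mathsf P\,G^{-1}\dd G(w)\,\ph=2\sum_e\kappa_e(w)\sqrt{m_e}\,\theta_e(\ph)\,\mathsf P\mathsf n_e.
\end{equation}

Regard $(\C^d,\|\cdot\|)$ as a Euclidean space of dimension~$2d$, and let $\|\cdot\|_1$ denote the trace norm of its endomorphisms. Each term of~\eqref{eqdG} has real rank at most~$2$. Each term of~\eqref{eqdphi}, as a function of~$w$, has real rank at most~$1$. By \eqref{eqkappa} and~\eqref{eqphibound}, we get along the trajectory
\begin{equation}\label{eqtrace}
\|G^{-1}\dot G\|_1+\|\ga'\,\dd V\|_1\le C\sqrt M\,\|\ph\|\,|\ga'|\le CM|\ga'|/\de.
\end{equation}

Let $\Xi(t)$ be the frame of $d$ vectors whose determinant is $\cJ(t,s)$, and let $\vol\Xi(t)$ be its real $d$-dimensional volume for the norm at~$y(t)$. The logarithmic derivative of this volume is the trace of $\ga'\dd V+\frac12G^{-1}\dot G$ composed with the orthogonal projection onto the real span of~$\Xi(t)$. It is thus bounded by~\eqref{eqtrace}, and so is the logarithmic derivative of $\det G$. Hadamard's inequality, applied after real orthogonalisation of the frame, gives
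\begin{equation}\label{eqHad}
|\cJ(t,s)|\le\frac{\vol\Xi(t)}{\sqrt{\det G(y(t))}}\le\ee^{CML/\de}\,\frac{\vol\Xi(0)}{\sqrt{\det G(y(0))}}.
\end{equation}

It remains to compare the last quotient with $|\cJ(0,s)|$. In case~(a), all the vectors of~$\Xi(0)$ lie in $\I\ze_0\R^d$. Since $G$ is real, the two numbers are equal.

In cases (b) and~(c), $n$ vectors of the frame span $\I\ze_0\R^d_o$, where $\R^d_o=\{w\in\R^d\mid w_o=0\}$. The remaining one is a complex multiple of $\mathbf 1=(1,\dots,1)$. The quotient is therefore at most
\[
|\cJ(0,s)|\;\|\mathbf 1\|/\dist(\mathbf 1,\R^d_o).
\]
Let $b|w_o|^2$, with $b\ge1$, be the sum of the terms of~\eqref{eqnorm} which involve only~$w_o$. Then $\dist(\mathbf 1,\R^d_o)^2\ge b$. On the other hand $\|\mathbf 1\|^2\le b+CM$, because the edges of the tree do not contribute and $r(y_v)\ge\rho$ at $t=0$. The extra factor is thus at most $(1+CM)^{1/2}$.

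With~\eqref{eqHad}, this proves Lemma~\ref{lemkey}, and hence Theorem~\ref{thmmain}.\qed

\section{Proof of the result on the pendulum}\label{secpend}

The symmetry $Y(u,\tau)\mapsto Y(-u,-\tau)$, $f(\tau)\mapsto f(-\tau)$ exchanges the two signs in Theorem~\ref{thmpend}(ii), so we deal with~$Y^-$. By \eqref{eqRpend} and~\eqref{eqmodes},
\begin{equation}\label{eqfix}
Y_0=-(cY^2)_0,\qquad Y_k=-\frac{f_k}{\I k}I_kg'-(1-zI_k)(cY^2)_k\quad(k\ne0).
\end{equation}
Fix $\sigma>0$ with $\sum|f_k|\ee^{\sigma|k|}<\infty$. We measure functions on a given set by the norm $\sum_k\ee^{\sigma|k|}\sup|\ee^{-2u}Y_k|$.

\subsection{The unstable manifold}

Fixed-point constructions of this manifold are classical, see \cite{GOS}; here is the version we need. Let $\cD=\{\RE u+|\IM u|<1\}$. On~$\cD$ we have $c=O(\ee^{-2u})$ and $g'=O(\ee^{2u})$. For $\eps>0$, the formula
\[
I_k^-F(u)=\int_0^{\ee^{\I\pi\operatorname{sgn}(k)/4}\infty}\ee^{-\xi/\eps}F(u+\I\xi/k)\,\dd\xi
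\]
inverts $z-\I\pa_u/k$ on the holomorphic functions which are $O(\ee^{2u})$ on~$\cD$. The inverse is unique, because $\ee^{-\I kzu}$ does not decay along~$\R^-$. Its norm is at most~$\sqrt2\,\eps$.

With $I_k^-$ in place of~$I_k$ and $\eps$ small, \eqref{eqfix} is thus a contraction of a small ball whose radius does not depend on~$\eps$. Its fixed point~$Y^-$ has norm~$O(\eps)$ and is real for real $u,\tau$. The function $\int_{-\infty}^uY^-$ solves~\eqref{eqHJ}, so the graph $p=p^-$ is invariant. On this graph $\dd u/\dd t=1+2cY^-=1+O(\eps)$. Its orbits therefore tend exponentially to $(0,0)$ as $t\to-\infty$: it is the unstable manifold.

\subsection{Borel summation and proof of (i) and (ii)}

Since $zI_k=1+\frac\I kI_k\pa_u$, the formal series $W=zY$ satisfies
\begin{equation}\label{eqW}
W_0=-\eps(cW^2)_0,\qquad W_k=-\frac{f_k}{\I k}\Big(g'+\frac\I kI_kg''\Big)-(\eps-I_k)(cW^2)_k.
\end{equation}
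Fix $\eta>0$ and consider the domain $\{(u,\ze)\mid\RE u+|\IM\ze|<-\eta\}$. It is preserved by the integrals which define convolution and~$I_k$. For a scalar series~$\cM$ with non-negative coefficients, write $W\prec\cM$ if the norm of the constant term of~$W$ is at most the constant term of~$\cM$, and if $\hat W$ is holomorphic in this domain, with norm at most $\hat\cM(t)$ on its part $|\ze|=t$.

If $W\prec\cM$, then $cW^2\prec C\cM^2$. Moreover $\eps W$ and $\sum_{k\ne0}I_kW_k\ee^{\I k\tau}$ are $\prec\cM/(z-2)$, because $|\ee^{2\I\xi/k}|\le\ee^{2|\xi|}$. So all the Picard iterates of~\eqref{eqW} are majorised by the solution of
\[
\cM=C+C(1+\cM^2)/(z-2),
\]
which is a convergent series in~$1/z$. The iterates converge $\eps$-adically to~$W$. By Montel's theorem, $\hat W$ and $\hat Y$ are holomorphic in the domain, with norm at most $C\ee^{C|\ze|}$.

For small~$\eps$, the Laplace transform of~$\hat Y$ thus has norm $O(\eps)$ on $\{\RE u<-\eta\}$. Like the formal series, it satisfies $Y_0=-R(Y)_0$ and $(\I kz+\pa_u)Y_k=-\pa_uR(Y)_k$. On the wedge $\{\RE u+|\IM u|<-\eta\}$ it is therefore the fixed point of the contraction considered above. It coincides with~$Y^-$ there, hence on $\cD\cap\{\RE u<-\eta\}$. This proves~(ii).

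Statement~(i) for~$\hat Y$ is contained in Theorem~\ref{thmmain}(i). For~$\hat T$, let $\ga$ be a path with $\ga(0)=0$ and $\ga((0,1])\cap\Om^u=\emptyset$. Write
\[
T(u)=\int_{-\infty}^{u_1}Y+\int_{u_1}^uY,\qquad\RE u_1<-1-\max|\ga|.
\]
The Borel transform of the first term is holomorphic in a strip containing~$\ga$. By Theorem~\ref{thmmain}(ii), the second term is resurgent with singularities in $\Om^u+\Z(\frac\pi2+\I u_1)$. For almost every~$u_1$ this countable set does not meet $\ga((0,1])$, which has measure zero. So $\hat T$ continues along~$\ga$.

\subsection{The splitting: proof of (iii)}

Let $\mathcal A=\{\frac12<|u|<2,\ -\frac\pi4<\arg u<\pi\}$, and let $\kappa\in(0,1)$ be the harmonic measure of its side $\arg u=\pi$ at the point~$1$. Choose $N'$ such that $K=K_{N'}\ge K_N/\kappa$. Apply Theorem~\ref{thmmain}(i) near $u=0$, with $L=4K$. The set $\Om_L(u)$ consists of the points $m\pi/2+\I ku$, for finitely many pairs of integers $(m,k)$ which do not depend on~$u$. Choose $u_N<1/8$ so that $|ku|<\min\{1,\rho\}/4$ for these pairs when $|u|\le2u_N$.

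For $0<|u|\le2u_N$ and $-\frac\pi4\le\theta\le\pi$, define a path $\ga_{u,\theta}$ from $0$ to~$K$ by modifying the segment near each $m\pi/2$, $1\le m\le N'$. The path follows the circle $|\ze-m\pi/2|=1/2$ from the angle~$\pi$ to the angle~$\theta$. It crosses the disc along the diameter, avoiding the centre by a half-circle of radius~$|u|/2$. It then follows the circle from the angle $\theta-\pi$ to the angle~$0$. Its length is less than~$L$. Beyond its initial segment $[0,\rho/2]$, it avoids $\Om_L(u)$ as long as $|\theta-\arg u|<\pi/2$, for then the diameter is not parallel to~$\I u$. Put
\[
\mathcal E(u)=Y^-(u,\tau,\eps)-\int_{\ga_{u,\arg u}}\ee^{-\ze/\eps}\,\hat Y(u,\tau,\ze)\,\dd\ze.
\]

Fix $u_*\in(0,u_N)$. Locally in~$u$ the path of integration can be kept fixed, so $\mathcal E$ is holomorphic on $u_*\mathcal A$ and continuous on its closure. It is bounded there uniformly in $\eps$ and~$\tau$, since $\RE\ze\ge0$ on the paths.

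When $\arg u=\pi$, the path is the segment $[0,K]$ with small detours, and it lies in the strip $|\IM\ze|<|u|$. By~(ii), $\mathcal E$ is then the Laplace integral from $K$ to~$\infty$, which is $O(\ee^{-K/\eps})$. The two-constants theorem gives
\[
\mathcal E(u_*)=O(\ee^{-\kappa K/\eps})=O(\ee^{-K_N/\eps}).
\]

The path $\ga_{u_*,0}$ consists of~$\ga_N$ followed by a path on which $\RE\ze\ge K_N$. Therefore, at $u=u_*$,
\[
Y^-=\int_{\ga_N}\ee^{-\ze/\eps}\hat Y\,\dd\ze+O(\ee^{-K_N/\eps}).
\]
By~(ii), $Y^+$ is given by the same formula with the segment $[0,K_N]$ in place of~$\ga_N$. Subtracting, we obtain~(iii).\qed

\end{document}
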